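\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Ad}{\operatorname{Ad}}

\title[The fundamental inequality in rank two and three]{The fundamental inequality for cocompact lattices of rank two and three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be an irreducible cocompact lattice in a semisimple Lie group of real rank at most three, such as $SL_3(\mathbb{R})$ or $SL_4(\mathbb{R})$. Fix any finite generating set containing an element of infinite order. We prove that, for all weights outside a proper real analytic subset, the hitting measure of the random walk is singular and does not have full Hausdorff dimension.

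Along the way, we characterize equality in the fundamental inequality for these lattices: it holds if and only if the Green metric dominates the translation length.
\end{abstract}

\maketitle

Let $G$ be a connected semisimple linear Lie group without compact factors, of real rank $r$, and let $\Gamma<G$ be an irreducible cocompact lattice. Let $\mu$ be a probability measure on $\Gamma$ whose support is finite and generates a Zariski dense subgroup. The random walk
$$w_n := g_1 g_2\cdots g_n,$$
with independent increments of law $\mu$, converges almost surely to a point of the flag variety $\B=G/P$, where $P$ is a minimal parabolic subgroup. The law $\nu$ of this point is the \emph{hitting measure}. We compare it with the \emph{Lebesgue measure} $\lambda$, the probability measure on $\B$ invariant under a maximal compact subgroup.

Furstenberg \cite{Fu} constructed infinitely supported random walks on lattices with $\nu=\lambda$. Kaimanovich and Le Prince \cite{KL} conjectured that finite support forces $\nu$ to be singular. This fails for dense subgroups (\cite{BPS}, \cite{Bo}), and the conjecture is now stated for discrete ones. In our setting it is the following.

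\smallskip
\textbf{Question A.} \emph{Is $\nu$ always singular with respect to $\lambda$?}
\smallskip

For Fuchsian groups with cusps, singularity goes back to Guivarc'h and Le Jan \cite{GL}. For cocompact Fuchsian groups, Kosenko and Tiozzo \cite{KT1} treated the side pairings of centrally symmetric polygons. The general case was settled recently by B\'enard \cite{Be} and by Kosenko and Tiozzo \cite{KT2}. Bogachev \cite{Bog} extended the latter proof to cocompact real hyperbolic lattices with a convex cocompact codimension-one subgroup. These arguments use first cohomology of finite covers or codimension-one subgroups, and property (T) excludes both. When $G$ has property (T), singularity is known for discrete subgroups of infinite covolume (\cite{KZ}, \cite{LTV}). On a lattice in $SL_d(\mathbb{R})$, it is shown in \cite{KL} that \emph{some} finitely supported walk has singular hitting measure.

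We show that in rank at most three the answer to Question A is positive for almost all weights. For a finite set $S$, let $\mathcal{P}(S)$ be the open simplex of probability measures with support $S$.

\begin{theorem}\label{T:main}
Let $r\le 3$. Let $S\subset\Gamma$ be a finite set which generates a Zariski dense subgroup and contains an element $g$ of infinite order. There is a closed real analytic subset $\mathcal{E}\subset\mathcal{P}(S)$ of measure zero such that, for every $\mu\in\mathcal{P}(S)\setminus\mathcal{E}$, the hitting measure is singular and
$$\dim_H(\nu)<\dim\B .$$
Moreover, for every $\mu\in\mathcal{P}(S)$, only finitely many of the measures $(1-t)\mu+t\delta_g$, $0\le t<1$, belong to $\mathcal{E}$.
\end{theorem}

The theorem applies to every finite generating set of every torsion-free cocompact lattice in $SL_3(\mathbb{R})$, $SL_4(\mathbb{R})$, $Sp_4(\mathbb{R})$ or $SL_3(\mathbb{C})$, for instance. We do not prove that $\mathcal{E}$ is empty, so Question A is not completely settled here.

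\subsection*{The fundamental inequality}
Let $\kappa$ be the Cartan projection and let $\chi$ be the sum of the positive roots, counted with multiplicity. Put
$$|g|:=\chi(\kappa(g)),\qquad \ell(g):=\lim_{n\to\infty}\frac{|g^n|}{n}.$$
If $g\in SL_d(\mathbb{R})$ has singular values $s_1\ge\dots\ge s_d$, then $|g|=\sum_{i<j}\log(s_i/s_j)$. For $d=2$, the two quantities are the hyperbolic displacement and translation length. The \emph{entropy} and the \emph{drift} of the walk are
$$h:=\lim_{n\to\infty}\frac{H(\mu^n)}{n},\qquad \ell:=\lim_{n\to\infty}\frac{\E|w_n|}{n},$$
where $H$ is Shannon entropy. The growth rate of $\Gamma$ for $|\cdot|$ equals $1$, so Guivarc'h's fundamental inequality \cite{Gu} reads $h\le\ell$. Following Vershik \cite{Ve}, one asks:

\smallskip
\textbf{Question B.} \emph{When is $h=\ell$?}
\smallskip

Let $F_\mu(e,\gamma)$ be the probability that the walk ever visits $\gamma$, and let $d_\mu(e,\gamma):=-\log F_\mu(e,\gamma)$ be the \emph{Green metric}.

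\begin{theorem}\label{T:equiv}
If $r\le3$, the following are equivalent:
\begin{enumerate}
\item $h=\ell$;
\item $\dim_H(\nu)=\dim\B$;
\item $d_\mu(e,\gamma)\ge\ell(\gamma)$ for every $\gamma\in\Gamma$;
\item there is $C$ such that $d_\mu(e,\gamma)\ge|\gamma|-C$ for every $\gamma\in\Gamma$.
\end{enumerate}
If they fail, then $\nu$ is singular.
\end{theorem}

In rank one, this is essentially the criterion of Blach\`ere, Ha\"issinsky and Mathieu (\cite{BHM}, see also \cite{GT}) on which \cite{KT1} is based. There, for walks generating $\Gamma$ as a semigroup, Theorem \ref{T:main} follows from the analyticity of entropy \cite{Go}. Both results depend on the hyperbolicity of $\Gamma$. Theorem \ref{T:equiv} also gives explicit tests, and the second one below extends the singularity criterion of \cite{KT1}.

\begin{corollary}\label{C:criterion}
Let $r\le3$. Then $h<\ell$ and $\nu$ is singular in each of these cases:
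\begin{enumerate}
\item $\mu(g)>e^{-\ell(g)}$ for some $g$;
\item the support of $\mu$ is $\{\gamma_1^{\pm1},\dots,\gamma_k^{\pm1}\}$ and $\sum_{i=1}^k \frac{2}{1+e^{\ell(\gamma_i)}}<1$.
\end{enumerate}
\end{corollary}

Our approach starts from the fact that a bi-infinite sample path follows a maximal flat. Given a function $\psi$ of mean zero on the space of Weyl chambers, we integrate it over a hyperplane of this flat transverse to the path, and call the expected value the \emph{flux} $\beta(\psi)$. If $h=\ell$, the integral converges (Sections \ref{S:entropy}--\ref{S:flux}). If also $r\le3$, the flux is zero (Section \ref{S:vanish}). Zero flux gives an upper bound for $\nu$ on \emph{every} small set (Section \ref{S:criterion}), and it is an analytic condition on $\mu$ (Section \ref{S:analytic}).

The guiding analogy is with directed polymers in dimension $1+(r-1)$. Their free energy is negative at every temperature in dimensions $1+1$ \cite{CV} and $1+2$ \cite{La}, but not in higher dimensions, so we do not expect the restriction on $r$ to be removable. We use no result about polymers. However, the coarse graining and the quadratic test function of Section \ref{S:vanish} are modelled on Lacoin's proof \cite{La}, and Proposition \ref{P:diffuse} adapts an idea of Junk and Lacoin \cite{JL}.

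\section{Preliminary results}

The letters $C,c$ denote positive constants which may change from line to line. Unless stated otherwise, they depend only on $G$, $\Gamma$ and $\mu$.

\subsection{Frames}
Fix a maximal compact subgroup $K$, a Cartan subspace $\fa$ with Euclidean norm $|\cdot|$, and a closed Weyl chamber $\fa^+$. Write $P=MAU$ and $P^-=MAU^-$ for the corresponding opposite minimal parabolic subgroups, and $\xi_0,\eta_0\in\B$ for the flags they fix. We give $G$ a left invariant, right $K$-invariant Riemannian metric. A vector $b\in\fa$ has \emph{depth} $L$ if $\alpha(b)\ge L$ for all simple roots $\alpha$.

The Iwasawa cocycle is defined by $gk\in Ke^{\sigma(g,k\xi_0)}U$ for $k\in K$. The Jacobian of $g$ at $\zeta\in\B$ is $e^{-\chi(\sigma(g,\zeta))}$. The function $|g|$ is symmetric, subadditive and comparable to $\log\|\Ad g\|$. The action of $g$ on $\B$, the function $\sigma(g,\cdot)$, and right multiplication by $g$ are all $Ce^{C|g|}$-Lipschitz. For $R\ge1$ and $\zeta\in\B$,
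\begin{equation}\label{E:count}
\sum_{\gamma\in\Gamma,\ |\gamma|\le R}e^{-|\gamma|}\frac{d\gamma_*\lambda}{d\lambda}(\zeta)\le CR^r,
\qquad\text{hence}\qquad
\sum_{\gamma\in\Gamma,\ |\gamma|\le R}e^{-|\gamma|}\le CR^r .
\end{equation}
Indeed, by discreteness the first sum is at most $C$ times the same integral over $\{|g|\le R+1\}$. This integral does not depend on $\zeta$, and the density of Haar measure in Cartan coordinates is at most $Ce^{\chi}$.

A \emph{frame} is a point $z\in G/M$, and its \emph{endpoints} are $(z\eta_0,z\xi_0)$. Two frames with the same endpoints differ by the right action of $A$. Each transverse pair $(\eta,\xi)$ is the pair of endpoints of exactly one frame of the form
$$z(\eta,\xi)=k\bar uM,\qquad k\in K,\ \bar u\in U^- .$$
Put $D(\eta,\xi):=|\bar u|$, and $D:=\infty$ on non-transverse pairs. We can also write
$$z(\eta,\xi)=k'ue^{q}M,\qquad k'\in K,\ u\in U,\ q=q(\eta,\xi)\in\fa .$$
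Here $k'M$ depends only on $\xi$, and $|u|+|q|\le CD$. We use two elementary facts.
\begin{itemize}
\item[(G1)] If $D(\eta,\xi)\le R$ with $R\ge1$, then $z$, $q$ and $D$ are $e^{CR}$-Lipschitz on the ball of radius $e^{-CR}$ around $(\eta,\xi)$.
\item[(G2)] If $g=k_1e^{\kappa(g)}k_2$, then $|\sigma(g,\zeta)-\kappa(g)|\le C(1+D(k_2^{-1}\eta_0,\zeta))$.
\end{itemize}
The first follows by translating a neighbourhood of $(\eta_0,\xi_0)$ by $k\bar u$. For the second, write $\zeta=k_2^{-1}\bar u\xi_0$ and $a=e^{\kappa(g)}$; the difference is then $\sigma(a\bar ua^{-1},\xi_0)-\sigma(\bar u,\xi_0)$.

\subsection{The path in its flat}
Let $(g_j)_{j\in\mathbb{Z}}$ be independent with law $\mu$. Let $\theta$ be the shift, let $\F_n$ be the $\sigma$-algebra generated by $(g_j)_{j\le n}$, and put $w_{-n}:=g_0^{-1}\cdots g_{-n+1}^{-1}$. Let $\xi$ and $\eta$ be the limit flags of $w_n$ and $w_{-n}$. They are independent, with laws $\nu$ and $\check\nu$. The following results of Guivarc'h--Raugi, Goldsheid--Margulis, Le Page and Guivarc'h can be found in \cite[Chapters 10, 13, 14]{BQ}. They also apply to the reversed walk.
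\begin{itemize}
\item[(R1)] The vector $v:=\lim\kappa(w_n)/n=\iint\sigma\,d\mu\,d\nu$ lies in the interior of $\fa^+$.
\item[(R2)] $\E\,d(w_n\zeta,\xi)\le Ce^{-cn}$ for every $\zeta\in\B$.
\item[(R3)] For every $\zeta\in\B$, the $\varepsilon$-neighbourhood of the set of flags not transverse to $\zeta$ has $\nu$-measure at most $C\varepsilon^c$.
\end{itemize}
Note that $\ell=\chi(v)$. The function $e^D$ is bounded by a negative power of the distance to the non-transverse pairs. So $D$ has exponential tails when one argument has law $\nu$, $\check\nu$ or $\lambda$, uniformly in the other argument.

From now on $z,q,D$ are evaluated at the random pair $(\eta,\xi)$, unless other arguments are shown. In the compact space $Y:=\Gamma\backslash G/M$ put
$$x:=\Gamma z,\qquad x^+:=\Gamma k'M .$$
The frames $w_n(z\circ\theta^n)$ and $z$ have the same endpoints. Hence $w_n(z\circ\theta^n)=ze^{\sigma_n}$ for a cocycle $(\sigma_n)_{n\in\mathbb{Z}}$ in $\fa$, and
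$$x\circ\theta^n=xe^{\sigma_n}.$$
The Iwasawa decomposition gives $\sigma_n=\iota\,\sigma(w_n^{-1},\eta)$, where $\iota$ is the opposition involution. So the increments of $\sigma_n$ are bounded and have mean $v$. For $n\ge0$, the vector $\sigma_n$ is $\F_n$-measurable and $\sigma_{-n}=-\sigma_n\circ\theta^{-n}$ is $\F_0$-measurable.

Finally, put $\xi_n:=w_n\zeta$ and $\eta_n:=w_{-n}\zeta'$ for $n\ge1$, where $\zeta,\zeta'$ have law $\lambda$ and are independent of each other and of the walk.

\begin{lemma}\label{L:path}
For $n\ge1$ and $R,L\ge0$:
\begin{enumerate}
\item $\PP(|\sigma_n-nv|\ge R\mid\F_0)\le Ce^{-cR^2/n}$;
\item $\PP(|\sigma_n-\kappa(w_n)|\ge R)\le Ce^{-cR}$;
\item if $b$ has depth $L$, then $d(xe^b,x^+e^{b+q})\le Ce^{CD-L}$;
\item outside an event of probability $Ce^{-cn}$, replacing $\xi$ by $\xi_n$, or $\eta$ by $\eta_n$, or both, moves $q$, $xe^b$ and $x^+e^b$ by at most $e^{-cn}$, for all $|b|\le cn$. This also holds for fixed $\zeta,\zeta'$.
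\end{enumerate}
\end{lemma}

\begin{proof}
The function $\sum_g\mu(g)\sigma(g^{-1},\cdot)$ is Lipschitz. By (R2) for the reversed walk, its Poisson equation has a bounded solution. So $\sigma_n-nv$ is within bounded distance of a martingale with bounded increments, and (1) is Azuma's inequality. Since $\eta$ is independent of $w_n$, (2) follows from (G2) and the tail bound for $D$. For (3), conjugate $u$ by $e^{b+q}$. For (4), use (R2) and (G1) on the event $D\le\varepsilon n$, with $\varepsilon$ small.
\end{proof}

\subsection{Mixing}
A \emph{test function} is a smooth real function on $Y$, also viewed as a function on $\Gamma\backslash G$. Integrals are taken for the Haar probability measure. We write $\|\psi\|$ for the $C^d$ norm, where $d$ is large enough for the number of functions involved. The next theorem is \cite[Theorem 1.1]{BEG}. Its spectral gap hypothesis holds for irreducible lattices by \cite{KS}.

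\begin{theorem}\label{T:BEG}
For every $k$ there are $d,C,c$ such that, for all smooth $\psi_1,\dots,\psi_k$ on $\Gamma\backslash G$ and all $z_1,\dots,z_k\in G$,
$$\Big|\int\prod_i\psi_i(yz_i)\,dy-\prod_i\int\psi_i\Big|\le C\exp\Big(-c\min_{i\ne j}|z_i^{-1}z_j|\Big)\prod_i\|\psi_i\| .$$
\end{theorem}

\begin{lemma}\label{L:isolated}
If $\int\psi_1=0$ and $|z_1^{-1}z_j|\ge L$ for all $j\ne1$, then
$$\Big|\int\prod_{i=1}^k\psi_i(yz_i)\,dy\Big|\le C_ke^{-c_kL}\prod_i\|\psi_i\| .$$
\end{lemma}

\begin{proof}
We group the points into clusters, as in \cite{BG}. Let $\varepsilon<1/2$ and $L_j:=\varepsilon^jL$. For some $0\le j\le k^2$, none of the mutual distances lies in $[L_{j+1},L_j)$. Being at distance less than $L_{j+1}$ is then an equivalence relation, and $z_1$ is alone in its class. Apply Theorem \ref{T:BEG} to the products over the classes, each recentred at one of its points. The main term is zero and the error is at most $Ce^{CL_{j+1}-cL_j}\prod\|\psi_i\|$. Take $\varepsilon$ small.
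\end{proof}

We also need mixing for functions which are regular in only some directions. The proof is Margulis's thickening argument.

\begin{lemma}\label{L:aniso}
Let $\phi_1,\phi_2$ be continuous functions on $\Gamma\backslash G$ bounded by $\Lambda$. Suppose that $\phi_1$ is $\Lambda$-Lipschitz along $P^-$-orbits and $\phi_2$ is $\Lambda$-Lipschitz along $P$-orbits. If $b$ has depth $L\ge0$, then
$$\Big|\int\phi_1(y)\phi_2(ye^b)\,dy-\int\phi_1\int\phi_2\Big|\le C\Lambda^2e^{-cL}.$$
\end{lemma}

\begin{proof}
Let $u\in U$, $\bar\pi\in P^-$, $\bar u\in U^-$ and $\pi\in P$ be $\varepsilon$-close to the identity. We claim that
$$\int\phi_1(yu\bar\pi)\,\phi_2(ye^b\bar u\pi)\,dy=\int\phi_1(y)\phi_2(ye^b)\,dy+O(\Lambda^2\varepsilon).$$
First remove $\bar\pi$ and $\pi$. Next write $u^{-1}(e^b\bar ue^{-b})=\bar\pi'u'$, with $\bar\pi'\in P^-$ and $u'\in U$ of size $O(\varepsilon)$. After a change of variable the integrand is $\phi_1(y\bar\pi'^{-1})\phi_2(ye^b\cdot e^{-b}u'e^b)$, which proves the claim.

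Now average the four elements against smooth bump functions. Since $UP^-$ and $U^-P$ are open in $G$, this replaces $\phi_1,\phi_2$ by smooth functions with the same means and with norms at most $\Lambda\varepsilon^{-C}$. Apply Theorem \ref{T:BEG}, and take for $\varepsilon$ a small power of $e^{-L}$.
\end{proof}

\section{Entropy estimates}\label{S:entropy}

For $B\subset\Gamma$ put $\omega(B):=\sum_{\gamma\in B}e^{-|\gamma|}$, and let
$$I_n:=\sum_\gamma\mu^n(\gamma)\log\big(\mu^n(\gamma)e^{|\gamma|}\big)=\E|w_n|-H(\mu^n).$$

\begin{lemma}\label{L:drop}
We have $h\le\ell$. If $h<\ell$, then $\dim_H(\nu)<\dim\B$, and so $\nu$ is singular.
\end{lemma}

\begin{proof}
By Jensen's inequality and \eqref{E:count}, $I_n\ge-\log(Cn^r)$. This gives $h\le\ell$.

Suppose that $\ell-h=3\varepsilon>0$. Let $E_n$ be the set of points $\gamma\zeta$ such that $\mu^n(\gamma)\ge e^{-n(h+\varepsilon)}$ and the Jacobian of $\gamma$ at $\zeta$ is at most $e^{-n(\ell-\varepsilon)}$. By the Shannon theorem for random walks and Birkhoff's theorem, almost surely $\xi=w_n(\xi\circ\theta^n)$ lies in $E_n$ for all large $n$. Let $\delta_n:=e^{-Cn}$ with $C$ large. The $\delta_n$-neighbourhood of $E_n$ has Lebesgue measure at most $Ce^{-\varepsilon n}$. Hence $E_n$ is covered by $C\delta_n^{c-\dim\B}$ balls of radius $\delta_n$, and $\liminf E_n$ has dimension at most $\dim\B-c$.
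\end{proof}

\begin{definition}
The measure $\mu$ is \emph{diffuse} if there are $p>1$ and $C$ such that
$$\sum_\gamma\mu^n(\gamma)^p\,e^{(p-1)|\gamma|}\le Cn\qquad\text{for all }n\ge1.$$
\end{definition}

\begin{proposition}\label{P:diffuse}
If $h=\ell$, then $\mu$ is diffuse.
\end{proposition}

\begin{proof}
We have $H(\mu^n)\ge nh$ by subadditivity, and $\E|w_n|\le n\ell+C$ by Lemma \ref{L:path}(2). Hence $I_n\le C$.

Let $B\subset\Gamma$ with $\tau:=\mu^k(B)>0$, and put $n:=k\lceil2/\tau\rceil$. Cut the first $n$ steps into blocks of length $k$. With probability at least $3/4$, the product of some block lies in $B$. By Lemma \ref{L:path}(2), with probability at least $3/4$,
$$\big||w_i^{-1}w_j|-\chi(\sigma_j-\sigma_i)\big|\le C\log n\qquad\text{for all }0\le i\le j\le n.$$
When both events occur, $w_n=\gamma_1\gamma\gamma_2$ with $\gamma\in B$, $|\gamma_1|,|\gamma_2|\le Cn$, and
$$|w_n|\ge|\gamma_1|+|\gamma|+|\gamma_2|-C\log n.$$
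Let $B'$ be the set of these values of $w_n$. Then $\mu^n(B')\ge1/2$, and $\omega(B')\le n^C\omega(B)$ by \eqref{E:count}. Applying the log-sum inequality to $B'$ and to its complement in the support of $\mu^n$, we get
$$C\ge I_n\ge-\mu^n(B')\log\omega(B')-C\log n .$$
Thus $\omega(B')\ge n^{-C}$. It follows that $\omega(B)\ge n^{-C}\ge(\tau/3k)^C$.

Take $B=\{\gamma:\mu^k(\gamma)e^{|\gamma|}>R\}$. Then $\omega(B)\le1/R$, so $\mu^k(B)\le3kR^{-1/C}$. Integrating in $R$ proves the claim for $1<p<1+1/C$.
\end{proof}

\begin{lemma}\label{L:Lp}
If $\mu$ is diffuse, the laws of $\xi_n$ and $\eta_n$ have densities of $L^p(\lambda)$ norm at most $Cn^C$.
\end{lemma}

\begin{proof}
Let $J_\gamma:=d\gamma_*\lambda/d\lambda$. By H\"older's inequality, with sums over the support of $\mu^n$,
$$\Big(\sum\mu^n(\gamma)J_\gamma\Big)^p\le\Big(\sum\mu^n(\gamma)^pe^{(p-1)|\gamma|}J_\gamma\Big)\Big(\sum e^{-|\gamma|}J_\gamma\Big)^{p-1}.$$
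Use \eqref{E:count} and integrate. The reversed walk is diffuse too, since $|\gamma^{-1}|=|\gamma|$.
\end{proof}

\section{Equidistribution away from the path}\label{S:side}

We call $b\in\fa$ \emph{$L$-sideways} if there are simple roots $\alpha,\alpha'$ with $\alpha(b)\ge L$ and $\alpha'(b)\le-L$. Throughout this section, $L\ge1$ and
$$\Psi(y)=\psi_1(ye^{b_1})\,\psi_2(ye^{b_2}),$$
where $\psi_1,\psi_2$ are test functions of norm at most $1$, $\int\psi_1=0$, the vector $b_1$ is $L$-sideways, and $|b_1-b_2|\ge L$.

\begin{lemma}\label{L:bilinear}
For measurable $\phi,\phi':\B\to[-1,1]$,
$$\Big|\iint\phi(\eta)\,\phi'(\xi)\,\Psi(\Gamma z(\eta,\xi))\,d\lambda(\eta)\,d\lambda(\xi)\Big|\le Ce^{-cL}.$$
\end{lemma}

\begin{proof}
Fix small balls around the identity in $U$ and $U^-$. For $u,\bar u$ in these balls, let $\rho(u,\bar u)$ be the element of $uU^-$ which sends $\xi_0$ to $\bar u\xi_0$. It is analytic in $(u,\bar u)$ and has endpoints $(u\eta_0,\bar u\xi_0)$. Also $\rho(u,e)=u$ and $\rho(e,\bar u)=\bar u$. Write $\rho_{ij}:=\rho(u_i,\bar u_j)$, and for $y\in\Gamma\backslash G$ put
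$$N(y):=\int\prod_{i,j\in\{0,1\}}\Psi(y\rho_{ij})\,du_0\,du_1\,d\bar u_0\,d\bar u_1\ \ge0 .$$
This is the fourth power of a Schatten norm of the kernel $\Psi(y\rho(u,\bar u))$. So this kernel has operator norm at most $N(y)^{1/4}$ on $L^2$.

We first show that
\begin{equation}\label{E:box}
\int N(y)\,dy\le Ce^{-cL}.
\end{equation}
For fixed $u_i,\bar u_j$, the integral in $y$ is a correlation at the eight points $\rho_{ij}e^{b_l}$. By Lemma \ref{L:isolated}, it suffices to show that $\rho_{00}e^{b_1}$ is at distance at least $cL-C$ from the other seven, outside a set of parameters of measure $Ce^{-cL}$. Put $\rho':=\rho_{00}^{-1}\rho_{ij}$, which is close to the identity.

For any root $\alpha''$, the diagonal block of $\Ad(e^{-b_1}\rho'e^{b_2})$ on $\mathfrak{g}_{\alpha''}$ has norm at least $\frac12e^{\alpha''(b_2-b_1)}$. This deals with the four points with $l=2$.

Now let $l=1$, and fix a regular $Z\in\fa$. If $j=1$, the $\mathfrak{g}_{-\alpha}$-component of $\Ad(\rho')Z$ is an analytic function of the parameters. It is not identically zero, as one sees by taking $u_0=u_1=\bar u_0=e$. So its norm is at least $e^{-L/2}$ outside a set of measure $Ce^{-cL}$. The same component of $\Ad(e^{-b_1}\rho'e^{b_1})Z$ is $e^{\alpha(b_1)}$ times larger, hence has norm at least $e^{L/2}$. If $(i,j)=(1,0)$, use the $\mathfrak{g}_{\alpha'}$-component in the same way. This proves \eqref{E:box}.

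We may assume that $L$ is large. Let $\delta:=e^{-\varepsilon L}$. By (G1), we can partition $\B$ into at most $\delta^{-C}$ cells with the following property: if a product of cells $I\times J$ meets $\{D\le\varepsilon L\}$, then $z$ stays on $I\times J$ within $\delta$ of a frame $z_0M$ with $|z_0|\le\varepsilon L$. The other products have total measure at most $C\delta^c$.

Fix such a product. By \eqref{E:box}, some $g\in G$ within $\delta$ of $z_0$ has $N(\Gamma g)\le\delta^{-C}e^{-cL}$. Parameterize $I\times J$ by $(\eta,\xi)=(gu\eta_0,g\bar u\xi_0)$. Then $u,\bar u$ are $O(\delta)$-close to the identity, and the two Jacobians are at most $\delta^{-C}$. The frames $z(\eta,\xi)$ and $g\rho(u,\bar u)M$ have the same endpoints and are $O(\delta)$-close, so they differ by $e^a$ with $|a|\le C\delta$. Since $\Psi$ is $C$-Lipschitz along $A$, the integral over $I\times J$ is bounded by
$$C\delta\,\lambda(I)\lambda(J)+\delta^{-C}N(\Gamma g)^{1/4}.$$
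Sum over the products and take $\varepsilon$ small.
\end{proof}

\begin{proposition}\label{P:side}
Let $\mu$ be diffuse. If $W$ is $\F_0$-measurable and $W'$ is a function of $(g_j)_{j\ge1}$, then
$$\big|\E[WW'\Psi(x)]\big|\le C(|b_1|+|b_2|)^C\,e^{-cL}\,\|W\|_2\|W'\|_2 .$$
\end{proposition}

\begin{proof}
Assume $\|W\|_2=\|W'\|_2=1$, so that $\|WW'\|_2=1$. Let $n:=\lceil C(|b_1|+|b_2|)\rceil$. By Lemma \ref{L:path}(4), we may replace $(\eta,\xi)$ by $(\eta_n,\xi_n)$ at a cost $Ce^{-cL}$. Let $\varphi,\varphi'$ be the densities of $\eta_n,\xi_n$, and let $\Lambda:=e^{\varepsilon L}$. Discard the four events on which $|W|$, $\varphi(\eta_n)$, $|W'|$ or $\varphi'(\xi_n)$ exceeds $\Lambda$. By Lemma \ref{L:Lp} and Cauchy--Schwarz, this costs at most $Cn^C\Lambda^{-c}$. By independence, what remains is an integral as in Lemma \ref{L:bilinear}, with $|\phi|,|\phi'|\le\Lambda^2$. Take $\varepsilon$ small.
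\end{proof}

Every nonzero vector in $\ker\chi$ is positive on one simple root and negative on another. By compactness, $b$ is $c|b|$-sideways whenever $|b|\ge C|\chi(b)|$. Taking $\psi_2$ constant and $b_2=0$, we obtain for diffuse $\mu$ and $\int\psi=0$:
\begin{equation}\label{E:side}
\big|\E[WW'\psi(xe^b)]\big|\le Ce^{-c|b|}\,\|W\|_2\|W'\|_2\|\psi\|\qquad\text{if }|b|\ge C|\chi(b)| .
\end{equation}

\section{The flux}\label{S:flux}

In this section and the next one, $\mu$ is diffuse. Let $\vartheta(b):=\min(1,\max(0,\chi(b)))$ and
$$\Delta_n(b):=\vartheta(b-\sigma_{-n})-\vartheta(b).$$
This records whether the path crosses, between the times $-n$ and $0$, the level set of $\chi$ through $b$. It is $\F_0$-measurable, bounded by $1$, and zero unless $|\chi(b)|\le Cn$. If $\psi$ is a test function of mean zero, \eqref{E:side} gives
\begin{equation}\label{E:tail}
\big|\E[\Delta_n(b)\psi(xe^b)]\big|\le Ce^{-c|b|}\|\psi\|\qquad\text{for }|b|\ge Cn .
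\end{equation}

\begin{definition}
The \emph{flux} of a test function $\psi$ of mean zero is
$$\beta_n(\psi):=\int_\fa\E[\Delta_n(b)\psi(xe^b)]\,db .$$
We write $\beta:=\beta_1$ and $\Delta:=\Delta_1$.
\end{definition}

We now show that the flux can be detected far ahead of the walk. Write vectors of $\fa$ as $a=tv+s$, with $t=t(a)\in\mathbb{R}$ and $s\in\ker\chi$. Fix a smooth $f_1\ge0$, compactly supported in $\{1<t<3\}$. We require that, for $s$ in a large ball, $f_1$ depends only on $t$ and has integral $1$ in $t$. For large integers $T$ put
$$f_T(tv+s):=\frac1Tf_1\Big(\frac tTv+\frac s{\sqrt T}\Big),\qquad S_T\psi(y):=\int_\fa f_T(a)\psi(ye^a)\,da .$$
Thus $f_T\le C/T$ and $|\nabla f_T|\le CT^{-3/2}$. By Lemma \ref{L:path}(1), if the ball is large enough then
$$m_T:=\sum_{j\ge1}\E f_T(\sigma_j)\in[1/2,C]\qquad\text{for all large }T.$$

\begin{lemma}\label{L:detect}
Let $\psi$ be a test function of mean zero.
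\begin{enumerate}
\item $\E\,S_T\psi(x)=m_T\,\beta(\psi)+o(1)$ as $T\to\infty$.
\item Let $n\le\sqrt T$, and let $W\in[-1,1]$ and $a_0\in\fa$ be $\F_n$-measurable, with $|a_0|\le n$. Then
$$\big|\E[W\,S_T\psi(xe^{a_0})]-\E[W\,S_T\psi(x)]\big|\le Cn\,T^{-1/2}\|\psi\| .$$
\end{enumerate}
\end{lemma}

\begin{proof}
If $\chi(a)\ge1$, then
$$1=\sum_{j\ge1}\big(\vartheta(a-\sigma_{j-1})-\vartheta(a-\sigma_j)\big)=\sum_{j\ge1}(\Delta\circ\theta^j)(a-\sigma_j).$$
Insert this in the definition of $S_T\psi(x)$. In the $j$th term, substitute $b=a-\sigma_j$ and apply $\theta^{-j}$. We get
\begin{equation}\label{E:occupation}
\E\,S_T\psi(x)=\int_\fa\E[O_T(b)\Delta(b)\psi(xe^b)]\,db,\qquad O_T(b):=\sum_{j\ge1}f_T(b-\sigma_{-j}).
\end{equation}
By Lemma \ref{L:path}(1), the number of $j\ge1$ with $t(-\sigma_{-j})\le4T$ has $L^2$ norm at most $CT$. So for bounded $\chi(b)$, the $\F_0$-measurable variable $O_T(b)$ is bounded in $L^2$, and its Lipschitz constant in $b$ is $O(T^{-1/2})$ in $L^2$.

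In particular, $O_T(b)-O_T(0)$ and $O_T(0)\circ\theta^{-1}-O_T(0)=O_T(\sigma_{-1})-O_T(0)$ tend to zero in $L^2$. Every weak limit point of $O_T(0)-m_T$ is therefore shift invariant with mean zero, hence zero. So $O_T(b)-m_T\to0$ weakly for each $b$. Now (1) follows from \eqref{E:side} and dominated convergence.

For (2), repeat the derivation of \eqref{E:occupation} with the random function $W(f_T(\cdot-a_0)-f_T)$ in place of $f_T$. In the $j$th term, $W$ and $a_0$ get composed with $\theta^{-j}$. Only indices $j\ge cT>n$ contribute. So the new sum is again $\F_0$-measurable, and its $L^2$ norm is at most $CnT^{-1/2}$. Apply \eqref{E:side}.
\end{proof}

\section{The case of rank at most three}\label{S:vanish}

In this section we prove the following.

\begin{theorem}\label{T:vanish}
If $r\le3$ and $\mu$ is diffuse, then $\beta_n(\psi)=0$ for all $n\ge1$ and all test functions $\psi$ of mean zero.
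\end{theorem}

The rank is used only through the following fact: the support of $f_T$ has volume $O(T^{1+(r-1)/2})=O(T^2)$, so that $\|f_T\|_2\le C$.

\subsection{Flux and variance}
For a test function $\Psi$ of mean zero, put
$$V(\Psi):=\int_\fa\Big|\int\Psi(y)\Psi(ye^a)\,dy\Big|\,da,\qquad Q_R(y):=\sup_{|a|\le R\sqrt T}|S_T\Psi(ye^a)| .$$

\begin{lemma}\label{L:moments}
For every even $m\ge4$, we have $\limsup_{T\to\infty}\|Q_4\|_{L^m}\le C_mV(\Psi)^{1/2}$, with $C_m$ independent of $\Psi$.
\end{lemma}

\begin{proof}
Apply the Sobolev inequality on the ball of radius $4\sqrt T$ in $\fa$. It then suffices to bound the $L^m$ norm of $\int f(a)\Psi(ye^a)\,da$, where $f$ is $f_T$ or $\sqrt T$ times a partial derivative of $f_T$. In each case $|f|\le C/T$, and the support of $f$ has volume $O(T^2)$. Expand the $m$th moment as an integral over $(a_1,\dots,a_m)$.

By Lemma \ref{L:isolated}, the tuples in which some point is at distance at least $\log^2T$ from all others contribute $o(1)$. For the other tuples, join two points when their distance is at most $\log^3T$. Each component has at least two points. Tuples with fewer than $m/2$ components have volume $O(T^{m-2}\log^{C}T)$, so they contribute $o(1)$.

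The remaining tuples consist of $m/2$ pairs of diameter at most $\log^2T$, at mutual distance at least $\log^3T$. By Theorem \ref{T:BEG}, their correlation is the product of the correlations of the pairs, up to an error smaller than any power of $T$. They contribute at most $C_m(\|f\|_2^2V(\Psi))^{m/2}+o(1)$.
\end{proof}

Lemma \ref{L:Lp} compares the walk with Haar measure only up to a power of $T$. We remove this loss by multiplying $\log T$ independent copies of the same quantity.

\begin{proposition}\label{P:variance}
There is $C$ such that $|\beta(\Psi)|\le CV(\Psi)^{1/2}$ for every test function $\Psi$ of mean zero.
\end{proposition}

\begin{proof}
Let $n:=C_1T$, where $C_1$ is a large integer, and let $k:=\lceil\log T\rceil$. Call a quantity \emph{negligible} if it is $O_\Psi(e^{-c\sqrt T})$. Since $Q_4=O_\Psi(T)$, a negligible quantity remains so after multiplication by $O(k)$ factors $Q_4$.

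Let $\zeta_0,\dots,\zeta_{k-1}$ be new independent flags of law $\lambda$. Let $x_j^+$ be defined like $x^+$, with $\xi$ replaced by $g_{jn+1}\cdots g_{(j+1)n}\zeta_j$. The variables
$$X_j:=Q_1(x_j^+),\qquad 0\le j<k,$$
are independent and identically distributed.

Next let $y_*:=\Gamma k_*\pi$. Here $k_*\in K$ is uniform subject to $k_*\xi_0=\xi_{C_1kn}$, and $\pi$ is independent and uniform in the unit ball of $P$. By Lemma \ref{L:Lp}, the law of $y_*$ has a density on $\Gamma\backslash G$ of $L^p$ norm at most $T^C\le e^{Ck}$.

Finally, fix a $1$-dense lattice in $\fa$. Let $b_j$ be a point nearest to $\sigma_{jn}$ in its dilate by $\sqrt T$. Fix a small $\varepsilon>0$. We claim that, outside an event of negligible probability and up to negligible errors,
\begin{equation}\label{E:compare}
|b_{j+1}-b_j-nv|\le\varepsilon T,\qquad |S_T\Psi(x)|\le X_0,\qquad X_j\le Q_4(y_*e^{b_j}).
\end{equation}
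The first bound is Lemma \ref{L:path}(1). We may also assume that $D\circ\theta^{jn}\le c\sqrt T$ for all $j$, so that $q_j:=q\circ\theta^{jn}$ has norm at most $\sqrt T/2$. Every $a$ within $4\sqrt T$ of the support of $f_T$ has depth $cT$. For such $a$, parts (3) and (4) of Lemma \ref{L:path} show that the points
$$x_j^+e^a,\qquad(x^+\circ\theta^{jn})e^a,\qquad xe^{\sigma_{jn}-q_j+a},\qquad y_*e^{\sigma_{jn}-q_j+q_0-a_\pi+a}$$
are within $O(e^{-cT})$ of each other in $Y$, where $e^{a_\pi}$ is the $A$-component of $\pi$. This gives the other two bounds.

Let $\mathbf b$ range over the possible values of $(b_0,\dots,b_{k-1})$ satisfying the first bound in \eqref{E:compare}, and put $\Phi_{\mathbf b}(y):=\prod_jQ_4(ye^{b_j})$. Fix an even $m\ge\max(4,2p/(p-1))$. By \eqref{E:compare} and the Cauchy--Schwarz and H\"older inequalities, up to a negligible error,
\begin{equation}\label{E:coarse}
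(\E X_0)^k\le\sum_{\mathbf b}\PP(\mathbf b)^{1/2}\big(\E\,\Phi_{\mathbf b}(y_*)^2\big)^{1/2}\le e^{Ck}\sum_{\mathbf b}\PP(\mathbf b)^{1/2}\,\|\Phi_{\mathbf b}\|_{L^m}.
\end{equation}
Lemma \ref{L:path}(1) gives $\PP(\mathbf b)\le\prod_jC\exp(-c|b_{j+1}-b_j-nv|^2/T)$. Hence $\sum_{\mathbf b}\PP(\mathbf b)^{1/2}\le C^k$.

For $1\le j<k$, apply Lemma \ref{L:aniso} with $b=Tv/2$ and
$$\phi_1(y):=\prod_{i<j}Q_4(ye^{b_i-b_j})^m,\qquad\phi_2(y):=Q_4(ye^{-Tv/2})^m .$$
The function $\phi_1$ involves only the values $\Psi(ye^a)$ with $a\in-\fa^+$, which are uniformly Lipschitz along $P^-$. Likewise, $\phi_2$ involves only $a\in\fa^+$. So we may take $\Lambda=e^{C\log^2T}$ for large $T$. By induction on $j$, we get $\int\Phi_{\mathbf b}^m=(\int Q_4^m)^k$ up to a negligible error.

Taking $k$th roots in \eqref{E:coarse} now gives
$$\E|S_T\Psi(x)|\le\E X_0+o(1)\le C\|Q_4\|_{L^m}+o(1),$$
with $C$ independent of $\Psi$. Let $T\to\infty$ and use Lemmas \ref{L:detect}(1) and \ref{L:moments}.
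\end{proof}

\subsection{Squaring the flux}
From $\psi$ we now build test functions whose flux is comparable to $\beta(\psi)^2$ and whose variance tends to zero.

\begin{proof}[Proof of Theorem \ref{T:vanish}]
The measure $\mu^n$ is diffuse and satisfies our standing assumptions, and its flux $\beta_1$ is the flux $\beta_n$ of $\mu$. So it suffices to prove $\beta(\psi)=0$. In this proof constants may depend on $\psi$. For a large integer $J$, put $T:=4^J$ and
$$f:=\frac1J\sum_{j=J}^{2J-1}f_{4^j},\qquad\phi(y):=\int f(a)\psi(ye^a)\,da,\qquad\Psi:=\psi\phi-\int\psi\phi .$$
The summands of $f$ have disjoint supports in $\{T\le t\le T^2\}$, so $\|f\|_2^2\le C/J$. Also $\|f\|_1\le T^C$, $\|\Psi\|\le e^{CT^2}$ and $|\int\psi\phi|\le Ce^{-cT}$.

\smallskip
\emph{The variance.} By Theorem \ref{T:BEG}, the range $|a|\ge T^3$ contributes $o(1)$ to $V(\Psi)$. For $|a|\le T^3$, we must bound the correlation of $\psi$ at the points $0,a_1,a,a+a_2$, where $a_1,a_2$ lie in the support of $f$. Let $L$ be the largest distance from one of these points to the set of the other three. Since $t(a_1),t(a_2)\ge T$, either $L\ge cT$, or $0$ is within $L$ of $a$ and $a_1$ is within $L$ of $a+a_2$. By Lemma \ref{L:isolated}, the correlation is at most $Ce^{-cT}+Ce^{-c(|a|+|a_1-a_2|)}$. Integrating against $f(a_1)f(a_2)$, we get
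\begin{equation}\label{E:smallV}
V(\Psi)\le C\|f\|_2^2+o(1)=o(1)\qquad\text{as }J\to\infty.
\end{equation}

\emph{The flux.} In the integral defining $\beta(\Psi)$, the range $|b|\ge T^3$ contributes $o(1)$ by \eqref{E:tail}. On the remaining range, the constant $\int\psi\phi$ contributes $o(1)$. So does the range $\log^2T\le|b|\le T^3$, by Proposition \ref{P:side} with $b_1=b$, $b_2=b+a$ and $L=c\log^2T$. Hence
\begin{equation}\label{E:local}
\beta(\Psi)=\int_{|b|\le\log^2T}\E[\Delta(b)\psi(xe^b)\,\phi(xe^b)]\,db+o(1).
\end{equation}

Let $n:=\lceil\log^3T\rceil$ and $a_0:=\sigma_n-q\circ\theta^n$. By Lemma \ref{L:path}, each of the following holds up to an $L^1$ error smaller than any power of $T$, uniformly for $|b|\le\log^2T$:
\begin{itemize}
\item $\Delta(b)\psi(xe^b)$ equals a bounded $\F_n$-measurable variable $W$;
\item $a_0$ equals an $\F_{2n}$-measurable vector of norm at most $Cn$;
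\item $\phi(xe^{a_0})$ equals $\phi(x^+\circ\theta^n)$, which is independent of $\F_n$.
\end{itemize}
The function $\phi$ and its Lipschitz constant along $A$ are at most $T^C$. Apply Lemma \ref{L:detect}(2) to each summand of $f$, once with the shift $b$ and once with the approximation of $a_0$. This gives
$$\E[W\phi(xe^b)]=\E[W\phi(xe^{a_0})]+O(T^{-1/3})=\E[W]\,\E\,\phi(x^+)+O(T^{-1/3}).$$
The same argument with $W=1$ and $b=0$ gives $\E\,\phi(x^+)=\E\,\phi(x)+O(T^{-1/3})$. By Lemma \ref{L:detect}(1), $\E\,\phi(x)=\bar m\beta(\psi)+o(1)$, where $\bar m\in[1/2,C]$ is the average of the numbers $m_{4^j}$. Substituting in \eqref{E:local},
$$\beta(\Psi)=\bar m\,\beta(\psi)^2+o(1).$$
The left side tends to zero by Proposition \ref{P:variance} and \eqref{E:smallV}. Hence $\beta(\psi)=0$.
\end{proof}

\section{A criterion for singularity}\label{S:criterion}

For $\Sigma\subset\B$, let $\Sigma^\delta$ be its $\delta$-neighbourhood. The next statement does not assume that $\mu$ is diffuse.

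\begin{proposition}\label{P:upper}
Suppose that \eqref{E:tail} holds and $\beta_n(\psi)=0$, for all $n\ge1$ and all test functions $\psi$ of mean zero. Then, for every Borel set $\Sigma\subset\B$ and $0<\delta<1/2$,
\begin{equation}\label{E:upper}
\nu(\Sigma)\le C\,|\log\delta|^r\,\lambda(\Sigma^\delta).
\end{equation}
Moreover, conditions \textup{(2)} and \textup{(3)} of Theorem \ref{T:equiv} hold.
\end{proposition}

\begin{proof}
Let $\psi\ge0$ be a test function with $\int\psi=1$, and let $n:=\lceil C_1\log(2+\|\psi\|)\rceil$ with $C_1$ large. From $\beta_n(\psi-1)=0$ and \eqref{E:tail} we get
$$\int_{|b|\le Cn}\E[\Delta_n(b)\psi(xe^b)]\,db\le Cn^r .$$
Fix a ball $B\subset\{-2\le\chi\le0\}$ in $\fa$. Outside an event of probability $Ce^{-cn}$ we have $\chi(\sigma_{-n})\le-3$, and then $\Delta_n\ge1_B$ on $\fa$. The exceptional event contributes at most $Cn^re^{-cn}\|\psi\|\le Cn^r$. Therefore
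\begin{equation}\label{E:positive}
\E\int_B\psi(xe^b)\,db\le C\log^r(2+\|\psi\|).
\end{equation}

Choose $R$ so that $D\le R$ has probability at least $1/2$ whenever one argument is fixed and the other has law $\nu$ or $\check\nu$. For nonempty $\Sigma$, consider the frames $z(\eta,\xi)e^b$ with $\xi\in\Sigma$, $D(\eta,\xi)\le R$ and $b\in B$. They lie in a fixed compact set, and their $c\delta$-neighbourhood has Haar measure at most $C\lambda(\Sigma^\delta)$. By mollification there is a test function $\psi_0\ge0$, equal to $1$ on their image in $Y$, with
$$c\delta^C\le\int\psi_0\le C\lambda(\Sigma^\delta),\qquad\|\psi_0\|\le C\delta^{-C}.$$
We have $\E\int_B\psi_0(xe^b)\,db\ge c\,\nu(\Sigma)$. So \eqref{E:positive} for $\psi_0/\int\psi_0$ gives \eqref{E:upper}. Applied to balls, \eqref{E:upper} gives $\dim_H(\nu)=\dim\B$.

Now let $\gamma=k_1e^{\kappa(\gamma)}k_2\in\Gamma$ and $\Sigma:=\gamma\{\zeta:D(k_2^{-1}\eta_0,\zeta)\le R\}$. By the strong Markov property, $\nu(\Sigma)\ge F_\mu(e,\gamma)/2$. For $\delta=e^{-C(1+|\gamma|)}$, (G1) and (G2) give $\lambda(\Sigma^\delta)\le Ce^{-|\gamma|}$. Hence
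$$F_\mu(e,\gamma)\le C(1+|\gamma|)^r\,e^{-|\gamma|}.$$
Apply this to $\gamma^j$, use $F_\mu(e,\gamma)^j\le F_\mu(e,\gamma^j)$, and let $j\to\infty$. We obtain $d_\mu(e,\gamma)\ge\ell(\gamma)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:equiv}]
By Proposition \ref{P:diffuse}, Theorem \ref{T:vanish} and Proposition \ref{P:upper}, (1) implies (2) and (3). By Lemma \ref{L:drop}, (2) implies (1), and $\nu$ is singular if (1) fails.

By \cite{AMS} and \cite{Ben}, the Zariski dense semigroup generated by the support of $\mu$ contains a finite set with the following property: for each $\gamma\in G$, some $\gamma'$ in the set has $\ell(\gamma\gamma')\ge|\gamma|-C$. Since $d_\mu(e,\gamma\gamma')\le d_\mu(e,\gamma)+d_\mu(e,\gamma')$, (3) implies (4).

Finally, (4) gives $\mu^n(\gamma)\le F_\mu(e,\gamma)\le Ce^{-|\gamma|}$. So $I_n\le C$ and $h\ge\ell$, which is (1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:criterion}]
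In the first case $d_\mu(e,g)\le-\log\mu(g)<\ell(g)$. In the second case, the argument of \cite[Section 2]{KT1} gives an element $g$ of the support with $d_\mu(e,g)<\ell(g)$. That argument only lifts the walk to the free group on $k$ generators, so it applies to any group. In both cases, condition (3) of Theorem \ref{T:equiv} fails.
\end{proof}

\section{Varying the weights}\label{S:analytic}

Fix $S$ as in Theorem \ref{T:main}, and let
$$\mathcal{E}:=\{\mu\in\mathcal{P}(S):h=\ell\}.$$

\begin{lemma}\label{L:analytic}
Every $\mu_0\in\mathcal{E}$ has a neighbourhood in $\mathcal{P}(S)$ on which, for all $n$ and all test functions $\psi$ of mean zero, \eqref{E:tail} holds and $\beta_n(\psi)$ is a real analytic function of $\mu$.
\end{lemma}

\begin{proof}
Expectations refer to $\mu_0$, which is diffuse. Let $\mathcal{V}$ be the set of $\mu\in\mathbb{C}^S$ with $\sum_\gamma\mu(\gamma)=1$ and $|\mu(\gamma)|<e^\varepsilon\mu_0(\gamma)$ for all $\gamma\in S$. For $\mu\in\mathcal{V}$, the likelihood ratios
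$$W_j:=\prod_{i=-j+1}^{0}\frac{\mu(g_i)}{\mu_0(g_i)},\qquad W_j':=\prod_{i=1}^{j}\frac{\mu(g_i)}{\mu_0(g_i)}$$
are bounded by $e^{\varepsilon j}$.

Put $\Phi:=\Delta_n(b)\psi(xe^b)$, a function of $(w_{-n},\eta,\xi)$ whose definition does not involve the weights. Let $\Phi_j$ be obtained by replacing $(\eta,\xi)$ with $(\eta_j,\xi_j)$ and averaging over $\zeta,\zeta'$. For $j\ge j_0:=\lceil C(n+|b|)\rceil$, it depends only on $g_{-j+1},\dots,g_j$. By (R2) and Lemma \ref{L:path}(4),
$$\E|\Phi-\Phi_j|\le Ce^{-cj}\|\psi\| .$$
Consider the polynomials $R_j(\mu):=\E[W_jW_j'\Phi_j]$. Since $\mu$ has total mass $1$,
$$|R_{j+1}(\mu)-R_j(\mu)|=\big|\E[W_{j+1}W_{j+1}'(\Phi_{j+1}-\Phi_j)]\big|\le Ce^{(2\varepsilon-c)j}\|\psi\| .$$
For small $\varepsilon$, the $R_j$ therefore converge uniformly on $\mathcal{V}$ to a holomorphic function $R_\infty$. For $\mu\in\mathcal{V}\cap\mathcal{P}(S)$, its value is the expectation of $\Phi$ for the $\mu$-walk. Moreover,
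$$|R_\infty(\mu)|\le\big|\E[W_{j_0}W_{j_0}'\Phi]\big|+Ce^{(2\varepsilon-c)j_0}\|\psi\| .$$
If $|b|\ge Cn$, then \eqref{E:side} for $\mu_0$ bounds the first term by $Ce^{2\varepsilon j_0-c|b|}\|\psi\|$. Thus, for a small $\varepsilon$ independent of $n$, $b$ and $\psi$, we have $|R_\infty|\le Ce^{-c|b|}\|\psi\|$ on $\mathcal{V}$ when $|b|\ge Cn$. This is \eqref{E:tail}. For $|b|\le Cn$, the function $R_\infty$ is bounded in terms of $n$ and $\psi$. So its integral over $b$ is holomorphic on $\mathcal{V}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
If $\mu\notin\mathcal{E}$, then $\nu$ is singular and $\dim_H(\nu)<\dim\B$, by Lemma \ref{L:drop}.

By Theorem \ref{T:equiv}, $\mathcal{E}$ is defined by the inequalities $F_\mu(e,\gamma)\le e^{-\ell(\gamma)}$ for $\gamma\in\Gamma$. Each $F_\mu(e,\gamma)$ is an increasing limit of polynomials in $\mu$, so $\mathcal{E}$ is closed. Let $\mu$ lie in a neighbourhood given by Lemma \ref{L:analytic}. If $\mu\in\mathcal{E}$, all its fluxes vanish by Theorem \ref{T:vanish}. Conversely, if all its fluxes vanish, then $\mu\in\mathcal{E}$ by Proposition \ref{P:upper}. So near each of its points, $\mathcal{E}$ is the common zero set of a family of real analytic functions.

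Let $\mu\in\mathcal{P}(S)$, and let $\mu_t:=(1-t)\mu+t\delta_g$, where $t$ ranges over the open interval on which $\mu_t\in\mathcal{P}(S)$. This interval contains $[0,1)$. By analyticity, the closed set $\{t:\mu_t\in\mathcal{E}\}$ is either discrete or the whole interval. Elements of a cocompact lattice are semisimple and $g$ has infinite order, so $\ell(g)>0$. By Corollary \ref{C:criterion}, $\mu_t\notin\mathcal{E}$ for $t>e^{-\ell(g)}$. Hence the set is discrete, and it has finitely many points in $[0,1)$. Fubini's theorem along the segments ending at $\delta_g$ shows that $\mathcal{E}$ has measure zero.
\end{proof}

\end{document}
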